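\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{construction}[lemma]{Construction}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nrp}{Nrp}
\DeclareMathOperator{\Hyp}{Hyp}
\DeclareMathOperator{\Sim}{Sim}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GO}{GO}
\DeclareMathOperator{\PGO}{PGO}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KT}{\mathrm{KT}}

\title{Tits indices and the generic Kneser--Tits problem}
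\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an isotropic, simply connected, absolutely almost simple algebraic group and let $p$ be a prime. We show that the vanishing of the Whitehead group of $G$ over all $p$-special extensions of the base field depends only on the Tits $p$-index of $G$, and not on the group, the field or the characteristic.

We then decide this question for every index. The answer is negative exactly in type $A$ over a division algebra of degree divisible by $p^2$ and, for $p=2$, in type $D$ over a division algebra of degree divisible by $8$ and for the indices $E_{7,1}^{66}$, $E_{8,1}^{91}$ and $E_{8,1}^{133}$. Every group with one of these $p$-indices violates the Kneser--Tits conjecture over its own function field and is not retract rational.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be an isotropic, simply connected, absolutely almost simple group over a field $k$. For an extension $K/k$, let $G(K)^+$ be the subgroup generated by the $K$-points of the unipotent radicals of the parabolic $K$-subgroups. The Kneser--Tits problem \cite{Tit78,Gil09} asks whether the Whitehead group $W(K,G)=G(K)/G(K)^+$ is trivial. Its essential case is that of relative rank one \cite{PR85}, where the groups are described by structurable division algebras in characteristic different from $2$ and $3$ \cite{BDS19}. Smet \cite{Sme25} described several families of rank one groups in all characteristics, including those of index $E_{7,1}^{66}$ and $E_{8,1}^{133}$, by division hermitian cubic norm structures. As noted there, comparing their projective elementary groups with the groups of rational points leads to the Kneser--Tits problem.

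Counterexamples were found by Platonov in type $A$ \cite{Pla76} and by Monastyrny\u{\i} and Yanchevski\u{\i} in type $D$ \cite{MY91}. Positive answers are known for many exceptional indices \cite{CP98,Gar07,Pra08,PTW12,ACP21,Tha22}, and for all groups over fields of cohomological dimension at most $2$ \cite{Ces26}.

The counterexamples are special groups, built using valuations. They do not tell us whether a \emph{given} group satisfies $W(K,G)=1$ for all $K/k$, or equivalently, whether it is retract rational \cite[Th\'eor\`eme 5.9]{Gil09}. For $G=\SL_n(D)$, Suslin \cite{Sus91} conjectured that this happens only if the degree of the division algebra $D$ is squarefree. Merkurjev \cite{Mer93,Mer06} confirmed this when the degree is divisible by $4$.

We solve this problem for all isotropic groups, one prime $p$ at a time. A field is \emph{$p$-special} if the degree of each of its finite extensions is a power of $p$. We say that $G$ \emph{satisfies $\KT_p$} if $W(K,G)=1$ for every $p$-special field $K\supseteq k$. The \emph{$p$-index} of $G$ is its Tits index over a maximal prime-to-$p$ extension of $k$ \cite{DCG17}.

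First, we prove that two groups with the same $p$-index, over any two fields, either both satisfy $\KT_p$ or both fail to do so (Theorem \ref{thm: rigidity}). The proof is uniform in the type. It allows us to decide an index by looking at a single group.

Having reduced the problem in this way, we go through the indices (Theorem \ref{thm: classification}). In the notation of \cite{Tit66}, the group $G$ fails $\KT_p$ if and only if its $p$-index is
\begin{enumerate}
\item ${}^{1,2}A_{n,r}^{(d)}$ with $p^2\mid d$,
\item ${}^{1,2}D_{n,r}^{(d)}$ with $p=2$ and $8\mid d$, or
\item $E_{7,1}^{66}$, $E_{8,1}^{91}$ or $E_{8,1}^{133}$, with $p=2$.
\end{enumerate}
For each such group $W(k(G),G)\neq1$, and $G$ is not retract rational. For instance, in characteristic different from $2$, no group of index $E_{7,1}^{66}$ or $E_{8,1}^{91}$ is retract rational. The positive half of the classification concerns $p$-special fields only; see Remark \ref{rem: limits}.

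The starting point is one-invertibility, as used in \cite{Sme25}. A nontrivial element $u$ of a root group determines a grade reversing element $\tau_u$. Modulo the split torus, $u\mapsto\tau_u$ is a rational map on a weighted projective space, and it is defined at every rational point. For this reason the degrees of the maps obtained by multiplying the $\tau_u$ are invariant modulo $p$ under rational equivalence. They can thus be computed on general complete intersections, where they depend only on the index.

Degrees modulo $p$ on open varieties with anisotropic boundary are used in \cite{KM14} and underlie Vishik's isotropic Chow groups \cite{Vis22}. Our test groups combine Platonov's use of valuations with the fixed point method of \cite{RY00}. The one for $E_{8,1}^{91}$ is modelled on Gille's non-rational adjoint groups \cite{Gil97}.

\subsection{Outline}

In section 2, we study degrees modulo $p$ of rational maps with anisotropic boundary.

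Section 3 attaches such maps to an isotropic group and shows that their degrees decide $\KT_p$. It follows that only the $p$-index matters.

In the last section, we treat the classical and the exceptional indices and state the classification.

\section{Degrees modulo $p$}

We fix a prime $p$. Varieties are integral. Each field $k$ has a $p$-special algebraic extension $k_p$ whose finite subextensions have degree prime to $p$, and $k_p$ embeds in every $p$-special extension of $k$ \cite[\S101.B]{EKM08}. Note that $p$-special fields are infinite.

\subsection{Definitions and direct consequences}

A proper scheme over a field is \emph{$p$-anisotropic} if $p$ divides the degree of each of its closed points. Over a $p$-special field, this means that it has no rational point.

\begin{lemma}\label{lem: specialization}
If the special fibre of a proper scheme over a discrete valuation ring is $p$-anisotropic, then so is the generic fibre. If $B$ is $p$-anisotropic over $k$ and $H$ is a smooth $k$-variety with a rational point, then $B_{k(H)}$ is $p$-anisotropic.
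\end{lemma}
\begin{proof}
Specialization of zero-cycles preserves degrees \cite[\S20.3]{Ful98}. For the second claim, apply the first one repeatedly, along a regular system of parameters at the rational point.
\end{proof}

\begin{definition}
A \emph{family} over $k$ consists of
\begin{itemize}
\item a variety $\bar X$ obtained from a point by repeatedly taking the projective bundle of a vector bundle,
\item a dense open subset $X\subseteq\bar X$,
\item a morphism $\pi:X\to H$ to a connected reductive group of dimension $m\geq1$.
\end{itemize}
The family is \emph{anisotropic} if $\bar X\setminus X$ is $p$-anisotropic.

For a closed subvariety $Z\subseteq\bar X$ of dimension $m$, we set $\delta(Z)=[k(Z):k(H)]$ if $Z\cap X$ dominates $H$, and $\delta(Z)=0$ otherwise. We extend $\delta$ linearly to $m$-cycles.
\end{definition}

\begin{lemma}\label{lem: rational equivalence}
For an anisotropic family, $\delta$ induces a homomorphism $\CH_m(\bar X)\to\mathbb Z/p$.
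\end{lemma}
\begin{proof}
Let $Y\subseteq\bar X$ be a closed subvariety of dimension $m+1$ and let $f\in k(Y)^\times$. If $Y\cap X$ does not dominate $H$, then $\delta(\operatorname{div}f)=0$.

Otherwise, the generic fibre $C$ of $Y\cap X\to H$ is an integral curve over $k(H)$, which is closed in $X_{k(H)}$. Its closed points are the generic points of the $m$-dimensional subvarieties $Z\subset Y$ with $\delta(Z)\neq0$. The point corresponding to $Z$ has degree $\delta(Z)$ and local ring $\mathcal O_{Y,Z}$. So $\delta(\operatorname{div}f)$ is the degree of the divisor of $f$ on $C$.

On the closure $\bar C$ of $C$ in $\bar X_{k(H)}$, the divisor of $f$ has degree $0$. The points of $\bar C\setminus C$ lie in $(\bar X\setminus X)_{k(H)}$, so their degrees are divisible by $p$ by Lemma \ref{lem: specialization}.
\end{proof}

\subsection{Multidegrees}

\begin{construction}
Consider a family over an infinite field. Let $\mathcal L_1,\dots,\mathcal L_c$ be very ample line bundles on $\bar X$, where $c=\dim\bar X-m$, and let $B$ be the affine space $\prod_iH^0(\bar X,\mathcal L_i)$. By Bertini's theorem, the zero scheme $Z_b$ of a general $b\in B$ is a smooth, geometrically integral variety of dimension $m$. The morphism
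\[\{(x,b)\in X\times B\mid x\in Z_b\}\longrightarrow H\times B\]
is a morphism between varieties of the same dimension. Over a dense open subset it is therefore finite and flat of some degree, possibly $0$. This degree equals $\delta(Z_b)$ for general $b$. We call the integers obtained in this way the \emph{multidegrees} of the family.

The Picard group of $\bar X$ does not change under field extensions. Hence, neither does the set of multidegrees.
\end{construction}

\begin{proposition}\label{prop: multidegrees}
Consider a family over an infinite field $k$.
\begin{enumerate}
\item If the family is anisotropic and $p\nmid\delta(\Sigma)$ for some $m$-cycle $\Sigma$, then some multidegree is prime to $p$.
\item If $k$ is $p$-special and some multidegree is prime to $p$, then $\pi(X(k))$ generates $H(k)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By the projective bundle theorem, the Chow ring of $\bar X$ is generated by divisor classes, and each of these is a difference of very ample classes. So $\Sigma$ is rationally equivalent to an integral combination of general complete intersections. Now (1) follows from Lemma \ref{lem: rational equivalence}.

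For (2), choose $Z=Z_b$ over $k$ with $p\nmid\delta(Z)$. The map $Z\cap X\to H$ is finite and flat of degree $\delta(Z)$ over a dense open subset $\Omega$. The fibre over a point of $\Omega(k)$ has a closed point of degree prime to $p$, which must be rational. Thus $\Omega(k)\subseteq\pi(X(k))$. Since $H(k)$ is Zariski dense in $H$, we have $H(k)=\Omega(k)\Omega(k)^{-1}$.
\end{proof}

Anisotropy is not required in (2). This will allow us to pass from one group to all of its forms. To change the characteristic, we also use families over a discrete valuation ring. They are defined in the same way, with $H$ a reductive group scheme and $X$ dense in both fibres.

\begin{lemma}\label{lem: characteristic}
Consider a family over a discrete valuation ring $O$ with fraction field $F$ of characteristic $0$ and infinite residue field $k$. Suppose that its special fibre is anisotropic. Then the special fibre has a multidegree prime to $p$ if and only if the generic fibre has one.
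\end{lemma}
\begin{proof}
Both fibres are anisotropic by Lemma \ref{lem: specialization}. The groups $\CH_m(\bar X_k)$ and $\CH_m(\bar X_F)$ are generated by the fibres of smooth closed $O$-subschemes $Z$ with geometrically integral fibres. Indeed, it suffices to take general complete intersections over $k$ for sufficiently ample line bundles and to lift their equations. By Proposition \ref{prop: multidegrees}(1), it is enough to show that $\delta(Z_F)\equiv\delta(Z_k)\bmod p$ for such $Z$.

If $\delta(Z_F)=0$, then $\pi(Z\cap X)$ lies in the closure of a proper closed subset of $H_F$, so that $\delta(Z_k)=0$. Suppose that $\delta(Z_F)\neq0$. Let $v$ be the discrete valuation of $F(H)$ defined by $H_k$. As $F(Z)/F(H)$ is separable,
\[\delta(Z_F)=\sum_{w\mid v}e_wf_w.\]
Each $w$ has a centre $z$ on $Z_k$. If $z\notin X$, then $\bar X_k\setminus X_k$ has a point over the residue field of $w$, and $p\mid f_w$ by Lemma \ref{lem: specialization}. If $z\in X$, then $\pi(z)$ is the generic point of $H_k$. In that case $z$ is the generic point of $Z_k$, the valuation $w$ is the one defined by $Z_k$, and $e_wf_w=\delta(Z_k)$. This valuation occurs in the sum exactly when $\delta(Z_k)\neq0$.
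\end{proof}

\section{One-invertibility and the Whitehead group}

From now on, $G$ is isotropic, simply connected and absolutely almost simple. In this section, we attach families to $G$ and show that their multidegrees decide $\KT_p$.

We use two known facts about $R$-equivalence over an infinite field $K$.
\begin{itemize}
\item[(R1)] $G(K)^+$ is the group of $R$-trivial elements of $G(K)$ \cite[Th\'eor\`eme 7.2]{Gil09}. In particular, it contains the $K$-points of every split torus.
\item[(R2)] In characteristic $0$, the triviality of the group of $R$-equivalence classes of a connected reductive $K$-group is a stable birational invariant \cite[Proposition 11]{CTS77}.
\end{itemize}
By the big cell and Hilbert's Theorem 90, $G$ is stably birational to $Z_G(S)$ and to $Z_G(S)/S$ for every split torus $S\subset G$.

\subsection{Basic constructions}

Let $S$ be a maximal split torus of $G$, and put $L=Z_G(S)$ and $H=L/S$. Split groups have trivial Whitehead groups, so we assume that $H\neq1$. Let $\Phi$ be the set of non-divisible relative roots, with a positive system $\Phi^+$. The root group $U_\alpha$ of $\alpha\in\Phi$ has weights $\alpha$ and possibly $2\alpha$.

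\begin{construction}
Let $G_\alpha$ be the centralizer of the largest subtorus of $\ker\alpha\subset S$. The elements of $G_\alpha$ that normalize $S$ and induce the reflection $s_\alpha$ form a coset $N_\alpha$ of $L$. Multiplication
\[U_{-\alpha}\times N_\alpha\times U_{-\alpha}\longrightarrow G_\alpha\]
is an open immersion. As in \cite{Sme25}, we call $u\in U_\alpha$ \emph{one-invertible} if it lies in the image, and we write $\tau_u$ for its component in $N_\alpha$. The one-invertible elements form an $S$-stable open subset $U_\alpha^\circ\subseteq U_\alpha\setminus\{1\}$. For $s\in S$ we have $\tau_{sus^{-1}}=s\tau_us^{-1}\in\tau_uS$.
\end{construction}

\begin{construction}
The torus $S$ acts on $U_\alpha$ through $\alpha:S\to\Gm$. This grades $k[U_\alpha]$ as a polynomial ring in variables $v=(v_1,\dots,v_a)$ of degree $1$ and $z=(z_1,\dots,z_b)$ of degree $2$. The map $u\mapsto\tau_uS$ descends to the open subset $U_\alpha^\circ/\Gm$ of the weighted projective space $\Proj k[U_\alpha]$.

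We replace this space by a smooth one. Let $\bar X_\alpha$ be the quotient of $(\mathbb A^a\setminus0)\times(\mathbb A^{b+1}\setminus0)$ by the action
\[(r,s)\cdot(v;z,t)=(sv;rs^2z,rt)\]
of $\Gm^2$. It is the projective bundle of a vector bundle on $\mathbb P^{a-1}$. A homogeneous $f\in k[U_\alpha]$ of degree $2e$ gives the polynomial $t^ef(v,z/t)$. These polynomials define a morphism
\[\bar X_\alpha\to\Proj k[U_\alpha],\qquad(v;z,t)\mapsto\begin{cases}(v,z/t)&\text{if }t\neq0,\\(0,z)&\text{if }t=0.\end{cases}\]
A graded change of variables has the form $(v,z)\mapsto(Av,Bz+Q(v))$ with $Q$ quadratic, and it lifts to $\bar X_\alpha$. So the construction is independent of the variables.

Let $X_\alpha\subseteq\bar X_\alpha$ be the preimage of $U_\alpha^\circ/\Gm$. We obtain a morphism
\[X_\alpha\times X_\alpha\to H,\qquad(u,u')\mapsto\tau_u\tau_{u'}^{-1}S.\]
Put $X=\prod_{\alpha\in\Phi^+}X_\alpha^2$ and $\bar X=\prod_{\alpha\in\Phi^+}\bar X_\alpha^2$. Multiplying these morphisms in some fixed order gives $\pi_1:X\to H$. For $n\geq1$, we have the family
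\[\pi_n:X^n\to H,\qquad(x_1,\dots,x_n)\mapsto\pi_1(x_1)\cdots\pi_1(x_n).\]
\end{construction}

For every field $K/k$, the image of $\bar X_\alpha(K)$ in $\Proj k[U_\alpha]$ consists exactly of the classes of the elements of $U_\alpha(K)\setminus\{1\}$.

\begin{lemma}\label{lem: hua}
Suppose that $S$ remains a maximal split torus over $K$. Then $\bar X(K)=X(K)$. Moreover, the image in $H(K)$ of any element of $L(K)\cap G(K)^+$ lies in $\pi_n(X^n(K))$ for some $n$.
\end{lemma}
\begin{proof}
By the Bruhat decomposition of $G_\alpha(K)$, every nontrivial element of $U_\alpha(K)$ is one-invertible. This gives the first claim.

The second one is a standard property of root data; see \cite[\S6.1]{BrT72}. The set $M_\alpha=\{\tau_u\mid1\neq u\in U_\alpha(K)\}$ satisfies $M_\alpha=M_\alpha^{-1}=M_{-\alpha}$. The group $N^+$ generated by all $M_\alpha$ is $N_G(S)(K)\cap G(K)^+$, by the Bruhat decomposition of $G(K)^+$. The sets $M_\alpha M_\alpha^{-1}$ with $\alpha\in\Phi^+$ generate a normal subgroup $L^+\subseteq L(K)$ of $N^+$. In $N^+/L^+$, each $M_\alpha$ becomes a single element $w_\alpha$, and
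\[w_\alpha^2=1,\qquad w_\alpha w_\beta w_\alpha^{-1}=w_{s_\alpha(\beta)}.\]
These relations present the Weyl group. Hence $L(K)\cap G(K)^+=L^+$. Each generator of $L^+$ maps into $\pi_1(X(K))$, as we may take $u=u'$ in all factors but one.
\end{proof}

\begin{definition}
A \emph{form} of $(G,S)$ is a pair $(G',S')$ over some field $K$, with $S'$ a split torus of $G'$, that becomes isomorphic to $(G,S)$ over a common extension of $k$ and $K$. We do not require $S'$ to be maximal.
\end{definition}

Since $S'$ is split, the subschemes $U_\alpha$ and $N_\alpha$ are defined over $K$ for any form. So the constructions above give families $\pi_n':X'^n\to H'$ over $K$, with $H'=Z_{G'}(S')/S'$. They need not be anisotropic. They become isomorphic to the $\pi_n$ over a common extension, and hence have the same multidegrees.

\subsection{A necessary and sufficient criterion}

\begin{proposition}\label{prop: criterion}
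Suppose that $k$ is $p$-special. The following are equivalent:
\begin{enumerate}
\item $G$ satisfies $\KT_p$,
\item for some $n$, the family $\pi_n$ has a multidegree prime to $p$,
\item for each form of $(G,S)$ over a $p$-special field $K$, the set $\pi_1'(X'(K))$ generates $H'(K)$,
\item for each form of $(G,S)$ over a $p$-special field $K$, we have $W(K,G')=1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Assume (1). The families $\pi_n$ are anisotropic by Lemma \ref{lem: hua}. Put $K=k(H)_p$. The Tits index of $G$ does not change over $K$, because $k$ is algebraically closed in $K$ and Lemma \ref{lem: specialization} applies to the varieties of parabolic subgroups. The generic point $\eta\in H(K)$ lifts to $L(K)$, and $L(K)\subseteq G(K)^+$ by assumption. By Lemma \ref{lem: hua}, we have $\eta=\pi_n(x)$ for some $n$ and some $x\in X^n(K)$. Let $\Sigma\subseteq\bar X^n$ be the closure of the image of $x$. Then $k(H)\subseteq k(\Sigma)\subseteq K$, so $\Sigma$ has dimension $\dim H$ and $p\nmid\delta(\Sigma)$. Proposition \ref{prop: multidegrees}(1) gives (2).

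All forms have the same multidegrees, so (2) implies (3) by Proposition \ref{prop: multidegrees}(2).

Assume (3) and put $L'=Z_{G'}(S')$. If $u$ is a one-invertible $K$-point of a root group of $G'$, then $\tau_u\in G'(K)^+$. Hence $L'(K)\subseteq S'(K)G'(K)^+=G'(K)^+$. Since $G'(K)$ is generated by the $K$-points of the big cell, we get (4).

Finally, (1) is a special case of (4).
\end{proof}

\begin{theorem}\label{thm: rigidity}
Let $G_1$ and $G_2$ be isotropic, simply connected, absolutely almost simple groups over arbitrary fields, and suppose that they have the same $p$-index. Then $G_1$ satisfies $\KT_p$ if and only if $G_2$ does.
\end{theorem}
\begin{proof}
Neither $\KT_p$ nor the $p$-index changes if we replace a base field $k$ by $k_p$. So we may assume that the base fields are $p$-special, and that the groups are not split. Over an algebraically closed field, the pair $(G,S)$ is determined by the Tits index \cite{Tit66}. If the characteristics agree, the two pairs are therefore forms of each other, and Proposition \ref{prop: criterion} applies.

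It remains to compare a group $G$ over a $p$-special field $k$ of positive characteristic with one group of the same $p$-index in characteristic $0$. Choose a complete discrete valuation ring $O$ with residue field $k$ and fraction field $F$ of characteristic $0$. The pair $(G,S)$ lifts to $O$ \cite[XXIV 1.21, XI 5.8]{SGA3}, and so do the parabolic subgroups of $G$. The Galois action on the Dynkin diagram of $G_F$ is that of $G$. It factors through a $p$-group, so its image is unchanged over $F_p$. By Lemma \ref{lem: specialization}, no new types of parabolic subgroups appear over $F_p$. Hence $G_F$ has the same $p$-index as $G$.

The root groups and big cells exist over $O$ \cite[XXVI]{SGA3}, and our constructions give families $\pi_n$ over $O$. Their special fibres are anisotropic. By Lemma \ref{lem: characteristic}, condition (2) of Proposition \ref{prop: criterion} holds for $G$ if and only if it holds for $G_{F_p}$.
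\end{proof}

\section{Classification of the indices}

By Theorem \ref{thm: rigidity}, it makes sense to say that a $p$-index satisfies $\KT_p$. We now decide this for each isotropic $p$-index. Until the last subsection, all fields have characteristic $0$.

\subsection{A fixed point criterion}

\begin{lemma}\label{lem: fixed points}
Let $(G,S)$ be the pair over $\C$ determined by a $p$-index. Let $A$ be a finite abelian $p$-group that acts on $G$ and fixes $S$ pointwise. Suppose that $\bar X(\C)^A\subseteq X(\C)$ and that $\pi_1(X(\C)^A)$ does not generate $H(\C)^A$. Then the index fails $\KT_p$.
\end{lemma}
\begin{proof}
Write $A=\prod_{i=1}^r\mu_{n_i}$. Put $K=\C((t_1))\cdots((t_r))_p$ and $E=K(t_1^{1/n_1},\dots,t_r^{1/n_r})$. Then $E/K$ is Galois with group $A$. This group preserves the natural valuation ring $O$ of $E$ and acts trivially on the residue field $\C$. Twisting by $E/K$ gives a form of $(G,S)$ with $X'(K)=X(E)^A$ and $H'(K)=H(E)^A$, for the diagonal actions. In particular, $H(\C)^A\subseteq H'(K)$.

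A point $x\in X'(K)$ extends to $\bar X(O)$. Its reduction is fixed by $A$, and hence lies in $X$. So $x\in X(O)$, and $\pi_1(x)\in H(O)$ reduces to an element of $\pi_1(X(\C)^A)$. Thus, an element of $H(\C)^A$ outside the group generated by $\pi_1(X(\C)^A)$ is also outside the group generated by $\pi'_1(X'(K))$. This contradicts condition (3) of Proposition \ref{prop: criterion}.
\end{proof}

\subsection{The classical indices}

We recall some classical results; see \cite{Tit78,Gil09}. In type $A$, the Whitehead group is the reduced Whitehead group $SK_1(D)$ of the underlying division algebra, or its unitary analogue. These vanish if the degree of $D$ is squarefree, by theorems of Wang and Yanchevski\u{\i}. The Whitehead group also vanishes in type $C$ and for spin groups of isotropic quadratic forms.

\begin{lemma}\label{lem: type A}
The $p$-index ${}^{1,2}A_{n,r}^{(d)}$ satisfies $\KT_p$ if and only if $p^2\nmid d$.
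\end{lemma}
\begin{proof}
Here $d$ is a power of $p$, so only the case $p^2\mid d$ needs proof. An outer form becomes an inner form with the same $d$ over a quadratic extension. So we may assume that $G=\SL_{r+1}(D)$.

Platonov \cite{Pla76} constructed a division algebra $D'$ of degree $p^2$ over a field $F$ of characteristic $0$ with $SK_1(D')\neq1$. This group is $p$-primary, so it injects into $SK_1(D'_{F_p})$ by a transfer argument. Now $\SL_{r+1}(M_{d/p^2}(D'_{F_p}))$, with the diagonal torus of $\SL_{r+1}$, is a form of $(G,S)$ that violates condition (4) of Proposition \ref{prop: criterion}.
\end{proof}

The remaining classical groups are the groups $\Spin(h)$, where $h$ is an isotropic skew-hermitian form over a division algebra $D$ of even degree $d$ with a symplectic involution $\sigma$. Put
\[R(D)=\{(a,c)\in\GL_1(D)\times\Gm\mid\Nrd(a)=c^2\}.\]
The following lemma reflects the known fact that the spinor Whitehead group depends only on $D$ \cite{MY91}.

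\begin{lemma}\label{lem: spin birational}
The group $\Spin(h)$ is stably birational to $R(D)$.
\end{lemma}
\begin{proof}
Write $h=\mathbb H\perp h_0$ with $\mathbb H$ a hyperbolic plane. The preimage of $\GL_1(D)\times\SO(h_0)$ in $\Spin(h)$ is the centralizer of a split torus, so it is stably birational to $\Spin(h)$. Over the open subset of $\SO(h)$ where $1+g$ is invertible, the spin cover is obtained by extracting a square root of $\Nrd((1+g)/2)$ \cite{Zas62}. For $g=(a,g_0)$, this function equals $\Nrd(a)\Nrd((1+g_0)/2)$ up to a square.

Using the Dieudonn\'e determinant, we can write the second factor as $\Nrd(b)$ with $b\in D\otimes k(\SO(h_0))$. The substitution $a\mapsto ab$ shows that the preimage is birational to $R(D)\times\SO(h_0)$. The group $\SO(h_0)$ is rational by the Cayley transform.
\end{proof}

\begin{lemma}\label{lem: type D}
The $2$-index ${}^{1,2}D_{n,r}^{(d)}$ satisfies $\KT_2$ if and only if $d\leq4$.
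\end{lemma}
\begin{proof}
We may assume that $d$ is even. The quotient of $R(D)$ by the split torus $\{(t,t^{d/2})\}$ is $\SL_1(D)/\mu_{d/2}$. For $d=2$ this is an affine quadric with a rational point. For $d=4$ it is the special orthogonal group of an Albert form of $D$. Both are rational, so $\KT_2$ holds for $d\leq4$.

Next, consider the index ${}^1D_{8,1}^{(8)}$, that is, $h=\mathbb H$ and $d=8$. We use Lemma \ref{lem: fixed points}. Over $\C$ we have $L=R(M_8)$ and $S=\{(t,t^4)\}$. The root group is the space of $\sigma$-symmetric matrices, and its one-invertible elements are the invertible matrices. A computation with $2\times2$ block matrices gives
\[\tau_x\tau_y^{-1}=(xy^{-1},\Nrp(x)/\Nrp(y)),\]
where $\Nrp$ is the pfaffian norm. The second coordinate is determined by being a square root of $\Nrd(xy^{-1})$ that equals $1$ for $x=y$.

Let $\Pi\subset\operatorname{Sp}_8(\C)$ be the tensor product of three copies of the quaternion group $Q_8\subset\SL_2(\C)$. The abelian group $A=\Pi/\{\pm1\}$ acts on $G$, and it acts on the root group and on $L$ by conjugation. Its eigenspaces in $M_8(\C)$ are the lines spanned by the elements of $\Pi$. So all fixed points of $\bar X$ lie in $X$.

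A symmetric $x\in\Pi$ satisfies $x^2=x\sigma(x)=1$, and it is either $\pm1$ or of trace zero. Its pfaffian characteristic polynomial is thus $(t\mp1)^4$ or $(t^2-1)^2$, so that $\Nrp(x)=1$. Therefore $\pi_1(X(\C)^A)$ lies in the image of the group $\Pi\times\{1\}$. The element $(1,-1)$ is fixed by $A$. It is not contained in $(\Pi\times\{1\})S$, since the only scalars in $\Pi$ are $\pm1$. Hence ${}^1D_{8,1}^{(8)}$ fails $\KT_2$.

Finally, suppose that $8\mid d$ and that $\Spin(h)$ satisfies $\KT_2$. By Lemma \ref{lem: spin birational}, (R1) and (R2), we may take $h=\mathbb H$. Let $D'$ be a division algebra of degree $8$ and exponent $2$ over a $2$-special field. The spin group of the hyperbolic plane over $M_{d/8}(D')$ gives a form of $(G,S)$, so it satisfies $\KT_2$ by Proposition \ref{prop: criterion}. By Lemma \ref{lem: spin birational}, so does the spin group of the hyperbolic plane over $D'$. This contradicts the previous case.
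\end{proof}

\subsection{The exceptional indices}

The Whitehead group of an exceptional group of relative rank at least $2$ is trivial over every field. This is the combined result of \cite{PR85}, \cite[\S6]{Gil09}, \cite{PTW12} and \cite{ACP21,Tha22}. The same holds for the rank one indices ${}^{3,6}D_{4,1}^9$ \cite{Pra08}, $F_{4,1}^{21}$ \cite{CP98}, ${}^2E_{6,1}^{29}$ \cite{Gar07} and $E_{7,1}^{78}$ \cite{ACP21,Tha22}. By \cite{Tit66}, the other isotropic exceptional indices are
\[{}^2E_{6,1}^{35},\quad E_{7,1}^{48},\quad E_{7,1}^{66},\quad E_{8,1}^{91},\quad E_{8,1}^{133}.\]
They occur as $p$-indices only for $p=2$ \cite{DCG17}.

\begin{lemma}\label{lem: heisenberg}
The indices $E_{7,1}^{66}$ and $E_{8,1}^{133}$ fail $\KT_2$.
\end{lemma}
\begin{proof}
We work over $\C$ and normalize the roots to have square length $2$. The torus $S$ is the image of the coroot of the highest root $\gamma$. The derived group $M$ of $L$ has type $D_6$ or $E_7$. Let $T$ be a maximal torus of $M$. The exponential map identifies the root group with $V\oplus\C$. Here $M$ acts trivially on $\C$, and preserves the symplectic form on $V$ given by the Lie bracket.

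The Weyl group of $M$ contains $-1$. Choose $\theta\in M$ that inverts $T$, and let $A$ be generated by $\theta$ and the $2$-torsion subgroup $T[2]$. Since $\theta^2\in T$ commutes with $\theta$, it lies in $T[2]$. So $A$ is a finite abelian $2$-group, which acts on $G$ by conjugation.

The weights of $T$ on $V$ are $\omega=\beta-\gamma/2$, where $\beta$ runs over the roots with $(\beta,\gamma)=1$. They have multiplicity one. If $\omega'\neq\pm\omega$ is another weight, then $(\omega,\omega')=\pm1/2$, so one of $\omega\mp\omega'$ is a root of $M$. A root of $M$ is not divisible by $2$ as a character of $T$, since it pairs to $-1$ with some coroot. Hence the eigenspaces of $T[2]$ in $V$ are the planes $V_\omega\oplus V_{-\omega}$.

On such a plane, $\theta$ exchanges the two lines and has determinant $1$. So its eigenvalues are $\pm\sqrt{-1}$, and both components of each eigenvector are nonzero. Suppose that the class of $(v,z)\in V\oplus\C$ in the weighted projective space is fixed by $A$. Then $(\theta v,z)=(sv,s^2z)$ for some $s$, and $s^2=-1$ if $v\neq0$. Thus either $v=0$ and $z\neq0$, or $z=0$ and $v$ is one of the eigenvectors just described.

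In both cases, $u=\exp(v,z)$ lies in a subgroup $\SL_3$ with positive roots $\gamma/2\pm\omega$ and $\gamma$. There it has the form
\[\begin{pmatrix}1&x&xy/2+z\\0&1&y\\0&0&1\end{pmatrix},\]
with either $x=y=0\neq z$ or $xy\neq0=z$. Its two upper right minors $xy/2\pm z$ are nonzero. So $u$ is the product of a lower unitriangular, an antidiagonal and a lower unitriangular matrix. Hence $u$ is one-invertible, and $\tau_u$ normalizes $ST$ and induces the reflection $s_\gamma$ on it.

It follows that $\bar X(\C)^A\subseteq X(\C)$ and that $\pi_1(X(\C)^A)\subseteq ST/S$. The class of $\theta$ lies in $H(\C)^A$ but not in $ST/S$. Lemma \ref{lem: fixed points} applies.
\end{proof}

For the other three indices, we use quadratic forms. For an even-dimensional form $q$ over $F$, let $\Sim(q)\subseteq F^\times$ be its group of multipliers. Let $\Hyp(q)$ be the subgroup generated by the norms from the finite extensions over which $q$ is hyperbolic. Merkurjev \cite{Mer96} proved that
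\begin{equation}\label{eq: merkurjev}
\PGO^+(q)(F)/R\cong\Sim(q)/F^{\times2}\Hyp(q).
\end{equation}
We also need two facts on a multiquadratic extension $k'/k$. If $[k':k]\leq4$, an element that is a norm from each quadratic subextension lies in $k^{\times2}N_{k'/k}(k'^\times)$ \cite[2.13]{EL76}. For suitable extensions of degree $8$ in characteristic $0$, this is false \cite{STW82}; see also \cite{Gil97}.

\begin{lemma}\label{lem: 91}
The index $E_{8,1}^{91}$ fails $\KT_2$.
\end{lemma}
\begin{proof}
Choose $k'=k(\sqrt{a_1},\sqrt{a_2},\sqrt{a_3})$ of degree $8$ and an element $\lambda\notin k^{\times2}N_{k'/k}(k'^\times)$ that is a norm from each quadratic subextension. Put $F=k((t_1))((t_2))((t_3))$. For $v\in\mathbb F_2^3$, write $a^v$ and $t^v$ for the square classes $\prod a_i^{v_i}$ and $\prod t_i^{v_i}$. The form
\[q=\mathop{\perp}_{v\neq0}t^v\langle1,-a^v\rangle\]
has dimension $14$, and $\lambda\in\Sim(q)$. Its Witt class is $\bigotimes_i\langle1,t_i\rangle-\bigotimes_i\langle1,a_it_i\rangle$, which lies in $I^3F$.

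We claim that $\Hyp(q)\subseteq F^{\times2}N_{k'/k}(k'^\times)$. Let $E/F$ be a finite extension with $q_E$ hyperbolic. Let $E_0$ be its maximal unramified subextension, with residue field $\ell$. For $x\in E^\times$, the element $y=N_{E/E_0}(x)$ is a multiplier of $q_{E_0}$ by Scharlau's norm principle. Modulo squares, $y=ct^w$ with $c\in\ell^\times$. Comparing residue forms, we find that
\[c\langle1,-a^v\rangle\cong\langle1,-a^{v+w}\rangle\quad\text{over }\ell,\text{ for all }v\in\mathbb F_2^3.\]
So $a^w$ is a square in $\ell$, and $c$ is a norm from each $\ell(\sqrt{a^v})$. There are two cases.
\begin{itemize}
\item If $[k'\ell:\ell]\leq4$, then $[\ell:k]$ is even and $c\in\ell^{\times2}N_{k'\ell/\ell}((k'\ell)^\times)$. Modulo squares, $N_{E/F}(x)$ equals $N_{\ell/k}(c)$, which lies in $k^{\times2}N_{k'/k}(k'^\times)$.
\item If $[k'\ell:\ell]=8$, then $w=0$ and $q_{E_0}$ is anisotropic. By Springer's theorem, the totally ramified extension $E/E_0$ has even degree. So it contains a ramified quadratic extension of $E_0$. A unit that is a norm from such an extension is a square. Hence $y$ is a square.
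\end{itemize}
This proves the claim, so $\lambda\notin F^{\times2}\Hyp(q)$. Taking norms shows that this remains true over every extension of odd degree. By \eqref{eq: merkurjev}, we have $\PGO^+(q)(F_2)/R\neq1$.

Since $q\in I^3F$, it comes from a torsor under the split group $\Spin_{14}$. This is the derived group of a Levi subgroup of the split group of type $E_8$, and the centre of that Levi subgroup is $\Gm$. Twisting gives a form $(G',S')$ of the pair of index $E_{8,1}^{91}$ with $H'=\PGO^+(q)$. By (R1) and (R2), $W(F_2,G')\neq1$. This violates condition (4) of Proposition \ref{prop: criterion}.
\end{proof}

\begin{lemma}\label{lem: positive}
The indices ${}^2E_{6,1}^{35}$ and $E_{7,1}^{48}$ satisfy $\KT_2$.
\end{lemma}
\begin{proof}
For the first index, the known results in higher rank leave us to show that $W(K,G)=1$ if $G$ has this index over a $2$-special field $K$. The derived group of $L$ is the special unitary group of an algebra of degree $6$. Its third fundamental representation occurs in the root group, so it is defined over $K$. Hence the algebra has exponent dividing $3$, and is therefore split, and the discriminant algebra is split too. So the derived group is $\SU(h)$, where $h$ is a hermitian form of rank $6$ whose trace form $q$ is anisotropic and lies in $I^3K$.

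We have $H=\SU(h)/\mu_2=\tilde H/\Gm$. Here $\tilde H$ is the group of similitudes $g$ of $h$ whose multiplier $\mu(g)$ satisfies $\det g=\mu(g)^3$. Hermitian forms are classified by their trace forms, and every element of norm one is the determinant of an isometry. Hence $\tilde H$ and $\GO^+(q)$ have the same multipliers over every extension of $K$. Their fibre product over $\Gm$ is thus birational both to $\tilde H\times\SO(q)$ and to $\GO^+(q)\times\SU(h)$. As $\SO(q)$ and $\SU(h)$ are rational, $G$ is stably birational to $\PGO^+(q)$. By \cite[Theorem 1.1]{PTW12}, an anisotropic $12$-dimensional form in $I^3K$ satisfies $\Sim(q)=\Hyp(q)$. Now \eqref{eq: merkurjev} gives $W(K,G)=1$.

For the second index, Theorem \ref{thm: rigidity} lets us choose the group. Take a $3$-fold Pfister form $\varphi$ and a quaternion algebra $Q$ whose five slots are independent variables. The anisotropic part $q$ of $\varphi\perp-\Nrd_Q$ has dimension $10$, trivial discriminant and Clifford invariant $[Q]$. So $\Spin(q)\times\SL_1(Q)$ is the anisotropic kernel of a group $G$ of index $E_{7,1}^{48}$ \cite{Tit66}. By Springer's theorem, this is also its $2$-index.

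In the simple coroots, $S$ is given by the cocharacter $(2,3,4,6,5,4,2)$. It meets the anisotropic kernel in a subgroup $\mu_4$ that maps onto the centres of both factors. Hence $H=\tilde H/\Gm$ with
\[\tilde H=\{(g,x)\in\GO^+(q)\times\GL_1(Q)\mid\mu(g)=\Nrd(x)\}.\]
Over any extension, the multipliers of $\tilde H$ are the common nonzero values of $\varphi$ and $\Nrd_Q$, because the multipliers of a Pfister form are its nonzero values. Let $Y$ be the rational variety given by $\varphi(y)=\Nrd_Q(y')\neq0$. The fibre product $\tilde H\times_{\Gm}Y$ is birational to $Y\times\SO(q)\times\SL_1(Q)$. Its generic fibre over $\tilde H$ is a product of two affine quadrics with rational points. So $\tilde H$ and $G$ are stably rational.
\end{proof}

\subsection{The classification}

We return to fields of arbitrary characteristic.

\begin{theorem}\label{thm: classification}
Let $G$ be an isotropic, simply connected, absolutely almost simple group over a field $k$, and let $p$ be a prime. Then $W(K,G)\neq1$ for some $p$-special field $K\supseteq k$ if and only if the $p$-index of $G$ is one of
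\begin{itemize}
\item ${}^{1,2}A_{n,r}^{(d)}$ with $p^2\mid d$,
\item ${}^{1,2}D_{n,r}^{(d)}$ with $p=2$ and $8\mid d$,
\item $E_{7,1}^{66}$, $E_{8,1}^{91}$ or $E_{8,1}^{133}$, with $p=2$.
\end{itemize}
In these cases, the generic point of $G$ is not the product of a central element and an element of $G(k(G))^+$. In particular, $W(k(G),G)\neq1$, the group $G(k(G))$ is not simple modulo its centre, and $G$ is not retract rational.
\end{theorem}
\begin{proof}
By Theorem \ref{thm: rigidity} and its proof, it suffices to prove the first claim in characteristic $0$. The listed indices fail $\KT_p$ by Lemmas \ref{lem: type A}, \ref{lem: type D}, \ref{lem: heisenberg} and \ref{lem: 91}. An isotropic index outside the list stays outside the list under field extensions. For these indices, we apply Lemmas \ref{lem: type A}, \ref{lem: type D} and \ref{lem: positive} and the known results recalled in the previous two subsections.

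Suppose that the generic point equals $zg$, with $z$ central and $g\in G(k(G))^+$. Then $z\in G(k)$. Moreover, $g$ is a product of points of the unipotent radicals of two opposite minimal parabolic $k$-subgroups \cite[6.2]{BoT73}. This factorization is defined on a dense open subset $\Omega\subseteq G$, so $\Omega(K)\subseteq zG(K)^+$ for all $K/k$. For infinite $K$ we get $G(K)=\Omega(K)\Omega(K)^{-1}=G(K)^+$. So $G$ satisfies $\KT_p$ and is not in the list. The statement on retract rationality follows from \cite[Th\'eor\`eme 5.9]{Gil09}.
\end{proof}

\begin{corollary}
Over a field of characteristic different from $2$, every simply connected group of index $E_{7,1}^{66}$ or $E_{8,1}^{91}$, and every isotropic spin group over a division algebra of degree divisible by $8$, has a nontrivial Whitehead group over its function field.
\end{corollary}
\begin{proof}
We check that the $2$-index is in the list. For the spin groups this is clear. For $E_{8,1}^{91}$ it follows from Springer's theorem. For $E_{7,1}^{66}$, the anisotropic kernel comes from an orthogonal involution on an algebra of degree $12$. If the algebra has index at most $2$, the involution stays anisotropic over extensions of odd degree, by Springer's theorem and \cite{PSS01}. If it has index $4$, isotropy over such an extension would give a Tits index of type $E_7$ in which exactly the vertices $1$ and $4$ are circled. There is no such index \cite{Tit66}.
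\end{proof}

\begin{remark}
Consider a division hermitian cubic norm structure whose group has index $E_{7,1}^{66}$ or $E_{8,1}^{133}$ \cite{Sme25}, and suppose that it remains division over all extensions of odd degree. Let $G$ be the simply connected cover of its group. Over $k(G)$ the structure is still division. By Theorem \ref{thm: classification}, its projective elementary group over that field is strictly smaller than the image of $G(k(G))$.
\end{remark}

\begin{remark}\label{rem: limits}
We do not claim that a group satisfying $\KT_p$ for all $p$ is retract rational. For classical groups in characteristic $0$, this does follow from the results used above. Our method leaves it undecided, for example, for a group of index $E_{8,1}^{133}$ whose relative rank grows over an extension of odd degree.
\end{remark}

\end{document}
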